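# Well-posedness of the hydrostatic Euler equations and the low Froude number limit under the Miles–Howard condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional inviscid, non-diffusive hydrostatic equations of a stratified fluid are locally well-posed in finite regularity when the initial Richardson number exceeds $1/4$ everywhere. No smallness is assumed. We also prove that they are the low Froude number limit of the stratified Euler equations in the Billant–Chomaz scaling, for as long as the limit flow stays regular and satisfies this condition. Data in $H^s$, $s\ge 8$, give solutions in $H^{s'}$ for all $s'<s-\frac12$. Both the constant $1/4$ and the loss of half a derivative are sharp. The proof rests on an energy estimate for the half-order time integral of the solution along particle paths.

## 1. Introduction and results

### 1.1 The problem

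Scrobogna [S] studied the viscous version of the strongly stratified system
$$\partial_tV+V\cdot\nabla V+\nabla P=\varepsilon^{-1}\theta e_3,\qquad \partial_t\theta+V\cdot\nabla\theta=-\varepsilon^{-1}V_3,\qquad \operatorname{div}V=0. \tag{1.1}$$
For fixed data, he proved global existence at small Froude number $\varepsilon$ and convergence to a layerwise two-dimensional flow. Charve [Ch] refined this result, and Widmayer [W] and Takada [Ta] treated the inviscid case.

In these works the vertical shear is negligible compared with the buoyancy frequency $1/\varepsilon$. Billant and Chomaz [BC] argued that strongly stratified inviscid flows select the vertical scale $\varepsilon$, at which the two are comparable. This scaling underlies the theory of stratified turbulence, and it is the one we study.

In a layer of depth $\varepsilon$, set $x_3=\varepsilon z$, $V=(u,\varepsilon w)$, $b=z+\theta$ and $p=P+z^2/2$. Then (1.1) becomes the case $\kappa=0$ of
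$$\rho Du+\nabla_hp=0,\qquad \varepsilon^2\rho Dw+\partial_zp=b,\qquad Db=0,\qquad \rho=1-\kappa b. \tag{1.2}$$
Here $(x,z)\in\Omega=\mathbb T^2\times(0,1)$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, $v=(u,w)$ and $D=\partial_t+v\cdot\nabla$. The parameter $\kappa\in[0,1]$ is fixed. For $\kappa>0$, (1.2) is the full density-dependent Euler system with gravity.

The velocity is always *admissible*, meaning that $\operatorname{div}v=0$ and $w=0$ at $z=0,1$. In particular
$$w=-\int_0^z\nabla_h\cdot u\,dz'. \tag{1.3}$$
The case $\varepsilon=0$ is the hydrostatic Euler system, also called the inviscid primitive equations. We write
$$U=(u,\varepsilon w,b),\qquad \mu=b_z-\tfrac14\rho|u_z|^2.$$
The strict *Miles–Howard condition* $\mu>0$ says that the Richardson number $b_z/(\rho|u_z|^2)$ exceeds $1/4$.

### 1.2 Previous results

- Miles [Mi] and Howard [Ho] showed that this condition excludes growing normal modes of steady shear flows. Chumakova et al. [C+] proposed it as a well-posedness criterion for unsteady hydrostatic flows.
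- The hydrostatic system is well-posed for analytic data [KTVZ]. For two-dimensional flows of constant density with convex velocity profiles, Sobolev well-posedness and the limit $\varepsilon\to0$ are due to Brenier, Grenier and Masmoudi–Wong [Br, G, MW].
- In general the system is ill-posed in Sobolev spaces [R, HN]. Bianchini, Coti Zelati and Ertzbischoff [BCE] proved ill-posedness, and failure of the limit, near a stably stratified shear flow with small Richardson number.
- Bianchini and Duchêne [BD] proved Sobolev well-posedness and convergence after adding a regularizing diffusivity.
- Without regularization, Desjardins, Lannes and Saut [DLS] and Fradin [F] obtained lifespans uniform in $\varepsilon$ when the perturbation and the shear are $O(\varepsilon)$.

Well-posedness in finite regularity under the Miles–Howard condition, and the justification of the limit, are stated as open problems in [BD, BCE, F]. The initial-value problem is still described as open in the September 2026 lectures [Du]. We solve both problems in the periodic channel.

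### 1.3 New results

Throughout, $\|\cdot\|$ is the norm of $L^2(\Omega)$. The spaces $C^k$ refer to space and time jointly, up to the boundary.

**Theorem 1 (well-posedness, uniformly in $\varepsilon$).** *Let $\varepsilon\in[0,1]$, $\delta>0$, and let $s\ge8$ be an integer. Suppose that $v_0$ is admissible, $U_0\in H^s$, $\rho_0\ge\delta$ and $\mu_0\ge\delta$.*

*(a) There are $T^*\in(0,\infty]$ and a $C^3$ solution $(v,b)$ of (1.2) on $[0,T^*)$ with these data, such that $\mu>0$ and*
$$U\in C([0,T^*);H^{s'})\quad\text{for all }s'<s-\tfrac12 .$$
*It is unique among $C^3$ solutions. If $T^*<\infty$, then $\sup_{t<T^*}(\|U\|_{H^6}+\|1/\mu\|_{L^\infty})=\infty$.*

*(b) If $\|U_0\|_{H^8}\le M_0$, then $T^*>T_0=T_0(M_0,\delta)>0$. On $[0,T_0]$,*
$$\mu\ge\delta/4,\qquad \|(v,b)\|_{C^3}\le C(M_0,\delta),\qquad \|U\|_{H^{s'}}\le C(s,s',M_0,\delta,\|U_0\|_{H^s}).$$

*(c) Two solutions as in (b), with the same $\varepsilon$, satisfy*
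$$\sup_{t\le T_0}\|U-\tilde U\|\le C(M_0,\delta)\,\|U_0-\tilde U_0\|_{H^1}.$$

*Neither $T_0$ nor the constants depend on $\varepsilon$.*

By interpolation, the solution map is continuous from $H^s$ to $C([0,T_0];H^{s'})$. The buoyancy need not be constant on the walls. Data independent of $x_2$, with $u_2=0$, give the two-dimensional setting of [BCE].

**Theorem 2 (the low Froude number limit).** *Let $v_0,b_0\in H^s$ satisfy the hypotheses of Theorem 1. Let $(v^\varepsilon,b^\varepsilon)$ be the solutions with these data, and $T^*_\varepsilon$ their lifespans. For every $T<T_0^*$ and all sufficiently small $\varepsilon>0$, we have $T^*_\varepsilon>T$ and*
$$\sup_{t\le T}\|(u^\varepsilon-u^0,\;b^\varepsilon-b^0)\|\le C\varepsilon^2 .$$
*Moreover $(u^\varepsilon,b^\varepsilon)\to(u^0,b^0)$ in $C([0,T];H^{s'})$ for all $s'<s-\frac12$.*

**Theorem 3 (sharpness).** *Let $\varepsilon=\kappa=0$.*

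*(a) For every $\ell\in(0,\frac14)$ there is a polynomial shear flow $\underline U$, with $u=(V(z),0)$, $b=B(z)$ and $B'>\ell V'^2$, near which Theorem 1 fails. Precisely, there are no $s,T,C>0$ such that all smooth admissible data sufficiently close to $\underline U$ in $H^s$ have a $C^3$ solution on $[0,T]$ satisfying*
$$\|U\|_{H^6}\le C,\qquad \|U-\underline U\|\le C\|U_0-\underline U\|_{H^s}.$$

*(b) Let $\underline U$ be the Couette flow $u=(z,0)$, $b=nz$, with $n>\frac14$. Let $s\ge8$ be an integer and $s'>s-\frac12$. For every sufficiently small $T>0$ there are smooth data $U_0^k\to\underline U$ in $H^s$ whose solutions satisfy $\|U^k(T)\|_{H^{s'}}\to\infty$.*

We do not treat the borderline cases $\min\mu_0=0$ and $s'=s-\frac12$, nor a free surface. The threshold $s\ge 8$ has not been optimized.

### 1.4 Method

The obstruction to an energy estimate is the term $\dot w\,u_z$ in the linearized equations, since by (1.3) the perturbation $\dot w$ costs a horizontal derivative.

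For a normal mode $e^{ik(x_1-ct)}$ of a shear flow $V(z)$, Howard [Ho] divides the vertical velocity by $(V-c)^{1/2}$. On such a mode, $ik(V-c)$ is the material derivative. This suggests applying $D^{-1/2}$ along the trajectories of an arbitrary flow. We do so in a way that preserves both divergence-free fields and gradients. The shear terms then cancel, leaving an energy that is positive when $\mu>0$.

Besides standard facts about Sobolev spaces, we use only the classical local theory for fixed $\varepsilon>0$ (see [Te, BV, DLS]; the buoyancy force is a term of order zero):

**(LE)** *For $\varepsilon>0$, smooth admissible data with $\min\rho_0>0$ generate a smooth solution of (1.2) on a maximal time interval. If this interval is bounded, some Sobolev norm of the solution is unbounded on it.*

Below, all times lie in $[0,T]$ with $T\le\bar T$. Constants may depend on $\bar T$, but never on $\varepsilon$.

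## 2. Half-integration along trajectories

For functions of time, set
$$Jf(t)=\frac1{\sqrt\pi}\int_0^t\frac{f(\tau)}{\sqrt{t-\tau}}\,d\tau,\qquad If(t)=\int_0^tf(\tau)\,d\tau .$$
Abel's identity is $J^2=I$. For $f\in C^1$ we also have
$$\partial_tJf=J\partial_tf+(\pi t)^{-1/2}f(0). \tag{2.1}$$
A *Volterra operator* with kernel $k$ is an operator $Kf(t)=\int_0^tk(t,\tau)f(\tau)\,d\tau$.

**Lemma 4.** *Let $a\in C^1([0,T])$ be scalar or matrix valued, and let $f$ be continuous. Then*
$$J(af)=aJf+K_aJf,$$
*where $K_a$ has the kernel*
$$k_a(t,\tau)=-\frac1\pi\int_0^1a'\big(\tau+\theta(t-\tau)\big)\sqrt{\frac{1-\theta}{\theta}}\,d\theta .$$
*In particular, $k_a$ is as regular as $a'$, and $k_a(t,t)=-\frac12a'(t)$.*

*Proof.* By density we may assume $f\in C^1$. Then $\phi=Jf$ is absolutely continuous, $\phi(0)=0$ and $f=J\phi'$. Fubini's theorem gives
$$J(af)(t)=\int_0^t\bar a(t,\tau)\phi'(\tau)\,d\tau,\qquad \bar a(t,\tau)=\frac1\pi\int_0^1\frac{a(\tau+\theta(t-\tau))}{\sqrt{\theta(1-\theta)}}\,d\theta .$$
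Integrate by parts, using $\bar a(t,t)=a(t)$ and $-\partial_\tau\bar a=k_a$. ∎

Now let $v\in C^3$ be admissible. Its flow $\Phi_t(y)$ preserves $\Omega$ and Lebesgue measure. We identify a function $f$ with $f(t,\Phi_t(y))$. Then $D$ becomes $\partial_t$, the $L^2$ norms are unchanged, and $J$ and $I$ act along trajectories, component by component. Define
$$[f]_t=\sup_{\tau\le t}\|Jf(\tau)\| .$$
Lemma 4 and the definition of $J$ give
$$[af]_t\le C\big(\|a\|_{L^\infty}+\|Da\|_{L^\infty}\big)[f]_t,\qquad [f]_t\le C\sup_{\tau\le t}\|f(\tau)\|. \tag{2.2}$$
The identity $f=f(0)+J^2Df$ gives
$$\|f(t)\|\le\|f(0)\|+C[Df]_t,\qquad [f]_t\le C\|f(0)\|+\int_0^t[Df]_\tau\,d\tau . \tag{2.3}$$

## 3. The main linear estimate

In this section the coefficients need not solve any equation.

**Proposition 5.** *Let $v=(u,w)$ be admissible, and let $\rho,n$ be scalar functions such that*
$$\|v\|_{C^3}+\|(\rho,n)\|_{C^2}\le\Lambda,\qquad \rho\ge\delta,\qquad \mu:=n-\tfrac14\rho|u_z|^2\ge\delta .$$
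*Let $\dot v=(\dot u,\dot w)$ be admissible, let $\dot v,\dot b\in C^1$, and let $\nabla\dot p$ be continuous. Suppose that*
$$\begin{aligned}\rho(D\dot u+\dot w\,u_z)+\nabla_h\dot p&=f,\\ \varepsilon^2\rho D\dot w+\partial_z\dot p-\dot b&=\varepsilon g,\\ D\dot b+n\dot w&=h,\end{aligned} \tag{3.1}$$
*with $F=(f,g,h)$ continuous. Then $\dot U=(\dot u,\varepsilon\dot w,\dot b)$ satisfies*
$$[\dot U]_t\le C(\Lambda,\delta,\bar T)\Big(\|\dot U(0)\|+\int_0^t[F]_\tau\,d\tau\Big).$$

*Proof.* We work in the variables $(t,y)$, so that $\partial_t=D$. The symbols $u_z$, $w_z$ and $\nabla$ still denote Eulerian derivatives. Regularity of coefficients and kernels refers to the time variables, with bounds uniform in $y$. Put
$$\phi=J\dot u,\qquad \psi=J\dot w,\qquad \sigma=I\psi,\qquad Z=(\phi,\varepsilon\psi,\sigma),$$
$$\Theta(t)=\|\dot U(0)\|+\int_0^t\big([F]_\tau+\|Z(\tau)\|\big)\,d\tau .$$
We will prove $\|Z\|\le C\Theta$. Note that $Z$ does not control $\psi$ uniformly in $\varepsilon$.

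**Step 0: remainders.** The letter $r$ denotes any function such that $\int_0^t\|r\|\le C\Theta(t)$ for all $t\le T$. It may change at each occurrence. Examples are $Z$, $JF$ and $t^{-1/2}\dot U(0)$. Three rules apply.

1. Remainders are preserved by bounded multipliers and by Volterra operators with bounded kernels. Also $\|Ir(t)\|\le C\Theta(t)$.
2. If $a$ and the kernel of $K$ are $C^1$, then $a\,Ir$ and $Kr$ are of the form $Ir$. Indeed, they vanish at $t=0$ and their time derivatives are remainders.
3. If $K$ has a $C^1$ kernel $k$, then
$$K\chi=k(t,t)I\chi-\int_0^t\partial_\tau k(t,\tau)\,I\chi(\tau)\,d\tau .$$
In particular $K\psi=r$.

For $a\in C^2$, it follows that
$$J(a\dot w)=\partial_t(a\sigma)+r,\qquad J(a\,\partial_t\dot u)=\partial_t(a\phi)+r,\qquad J(a\,\varepsilon\partial_t\dot w)=\partial_t(a\varepsilon\psi)+r. \tag{3.2}$$
The first identity comes from Lemma 4 and rule 3. For the second, write $a\,\partial_t\dot u=\partial_t(a\dot u)-(\partial_ta)\dot u$, and use (2.1) together with $J(a\dot u)=a\phi+Ir$. The third is proved in the same way.

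**Step 1: half-integrating the equations.** By (2.1) and (3.2), the last equation of (3.1) gives $\partial_tJ\dot b=-\partial_t(n\sigma)+r$. Hence
$$J\dot b=-n\sigma+Ir. \tag{3.3}$$
Let $m=(m_h,m_3)=-\nabla\dot p$. The first two equations give
$$Jm_h=\partial_t\big(\rho(\phi+u_z\sigma)\big)+r,\qquad Jm_3=\varepsilon\,\partial_t(\rho\,\varepsilon\psi)+n\sigma+\varepsilon r+Ir. \tag{3.4}$$
Integrating in time,
$$IJm_h=\rho(\phi+u_z\sigma)+Ir,\qquad IJm_3=\varepsilon r+Ir. \tag{3.5}$$

**Step 2: restoring orthogonality.** Let $A=\partial\Phi/\partial y$ and $S=(\partial_jv_i)_{ij}$. Then $\partial_tA=SA$, and $A^{\pm1}$ are $C^3$ in time. Define
$$Y=A\,J(A^{-1}\dot v),\qquad Q=A^{-\top}J(A^\top m).$$
At each time, $A^\top m=-\nabla_y\dot p$ is a gradient in $y$. At each time, $A^{-1}\dot v$ is orthogonal to all gradients in $y$, because
$$\int A^{-1}\dot v\cdot\nabla_yq\,dy=\int\dot v\cdot\nabla(q\circ\Phi_t^{-1})\,dx\,dz=0 .$$
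Both properties are preserved by $J$. Therefore
$$\int_\Omega Y\cdot Q\,dy=\int_\Omega J(A^{-1}\dot v)\cdot J(A^\top m)\,dy=0. \tag{3.6}$$

For $B=A^{-1}$ or $B=A^\top$, Lemma 4 and rule 3 give
$$B^{-1}J(B\chi)=J\chi-\tfrac12B^{-1}(\partial_tB)\,IJ\chi+K\,IJ\chi,$$
where $K$ has a $C^1$ kernel. The matrix $B^{-1}\partial_tB$ equals $-S$ in the first case and $S^\top$ in the second. Both $IJ\dot v=(I\phi,\sigma)$ and $IJm$ are remainders. By rule 2,
$$Y=J\dot v+\tfrac12S\,(I\phi,\sigma)+Ir,\qquad Q=Jm-\tfrac12S^\top IJm+Ir .$$
The last column of $S$ is $(u_z,w_z)$, and $I\phi$ is of the form $Ir$. Thus
$$Y_h=\phi+\tfrac12u_z\sigma+Ir,\qquad Y_3=\psi+\tfrac12w_z\sigma+Ir. \tag{3.7}$$
By (3.4) and (3.5),
$$\begin{aligned}Q_h&=\rho(\partial_t\phi+u_z\psi)+r,\\ Q_3&=\varepsilon^2\rho\,\partial_t\psi+n\sigma-\tfrac12\rho\,u_z\cdot(\phi+u_z\sigma)+\varepsilon r+Ir .\end{aligned}$$

**Step 3: the cancellation.** From (3.7),
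$$\partial_tY_h=\partial_t\phi+\tfrac12u_z\psi+r,\qquad \varepsilon\partial_tY_3=\varepsilon\partial_t\psi+r,\qquad \psi=Y_3+r .$$
Substituting, we find a remainder $r_*$ such that
$$\begin{aligned}Q_h&=\rho\,\partial_tY_h+\tfrac12\rho\,u_zY_3+r,\\ Q_3&=\varepsilon^2\rho\,\partial_tY_3-\tfrac12\rho\,u_z\cdot Y_h+\mu\sigma+Ir_*+\varepsilon r .\end{aligned} \tag{3.8}$$
Set $\zeta=\sigma+\mu^{-1}Ir_*$ and $W=(Y_h,\varepsilon Y_3,\zeta)$. Then $W$ is a remainder, and $Y_3=\partial_t\zeta+r$. The two shear terms in (3.8) cancel in the scalar product with $Y$, so
$$Y\cdot Q=\rho\,Y_h\cdot\partial_tY_h+\varepsilon^2\rho\,Y_3\,\partial_tY_3+\mu\,\zeta\,\partial_t\zeta+r\cdot W .$$

Consider the energy
$$\mathcal E=\int_\Omega\big(\rho|Y_h|^2+\varepsilon^2\rho Y_3^2+\mu\zeta^2\big)\,dy\ \ge\ \delta\|W\|^2 .$$
It is absolutely continuous and vanishes at $t=0$. By (3.6) and the boundedness of $\partial_t\rho$ and $\partial_t\mu$, we have $\mathcal E'\le\|r\|\,\mathcal E^{1/2}$. Hence $\|W\|\le C\Theta$.

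By (3.7) and the definition of $\zeta$, also $\|Z\|\le C\Theta$. Gronwall's lemma now bounds $\Theta(t)$ by $C(\|\dot U(0)\|+\int_0^t[F]_\tau d\tau)$. Finally, (3.3) gives $\|J\dot U\|\le C\Theta$. ∎

## 4. Nonlinear a priori estimates

We return to Eulerian variables. Multi-indices refer to $\partial=(\partial_t,\partial_1,\partial_2,\partial_z)$, and
$$|U(t)|_k=\sum_{|\alpha|\le k}\|\partial^\alpha U(t)\| .$$

**Lemma 6.** *Let $m\ge3$ be an integer. A smooth solution of (1.2) with $\rho\ge\delta$ satisfies $|U(t)|_m\le C(m,\delta,\|U(t)\|_{H^m})$.*

*Proof.* Fix $t$. Suppose that $\dot v$ is admissible and
$$\rho\dot u+\nabla_hq=f,\qquad \varepsilon^2\rho\dot w+\partial_zq=\varepsilon g .$$
We claim that
$$\|(\dot u,\varepsilon\dot w)\|_{H^k}\le C\|(f,g)\|_{H^k},\qquad 0\le k\le m-1. \tag{4.1}$$
For $k=0$, test the equations against $\dot v$. Assume the claim for $k-1$. Applying it to horizontal derivatives bounds $\nabla_h(\dot u,\varepsilon\dot w)$ in $H^{k-1}$, since $\nabla\rho\in H^{m-1}$ is a multiplier of $H^{k-1}$. The vertical derivatives are then bounded using
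$$\partial_z(\rho\dot u-f)=\varepsilon\nabla_h(\rho\,\varepsilon\dot w-g),\qquad \partial_z(\varepsilon\dot w)=-\varepsilon\nabla_h\cdot\dot u .$$
This proves (4.1).

Now let $j\le m-1$, and suppose that $\partial_t^iU$ is bounded in $H^{m-i}$ for $i\le j$. By (1.3), $\partial_t^iv$ is bounded in $H^{m-1-i}$. The field $\dot v=\partial_t^{j+1}v$ solves the system above with $q=\partial_t^j(p-\int_0^zb)$ and
$$\begin{aligned}f&=-\partial_t^j\Big(\rho\,v\cdot\nabla u+\nabla_h\!\int_0^zb\Big)-[\partial_t^j,\rho]\,\partial_tu,\\ g&=-\partial_t^j\big(\rho\,v\cdot\nabla(\varepsilon w)\big)-[\partial_t^j,\rho]\,\partial_t(\varepsilon w).\end{aligned}$$
Recall that $H^{l-i}\cdot H^{l-i'}\subset H^{l-i-i'}$ for integers $l\ge2$, $i,i'\ge0$ with $i+i'\le l$. This bounds $f$, $g$ and $\partial_t^{j+1}b=-\partial_t^j(v\cdot\nabla b)$ in $H^{m-1-j}$. Estimate (4.1) completes the induction on $j$. ∎

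**Proposition 7.** *Let $s\ge8$ be an integer. Suppose that a smooth solution of (1.2) on $[0,T]$ satisfies*
$$\|U(0)\|_{H^s}\le M_s,\qquad \sup_{t\le T}\|U\|_{H^6}\le M,\qquad \rho,\mu\ge\delta .$$
*Then*
$$\sup_{t\le T}|U|_{s-1}+\|(v,b)\|_{C^4}\le C(s,M_s,M,\delta,\bar T).$$
*For $s'<s-\frac12$, the norm $\sup_{t\le T}\|U\|_{H^{s'}}$ is bounded in terms of the same quantities, $s'$ and $T$.*

*Proof.* We may assume that $\sup_t|U|_{s-2}\le C$. For $s=8$ this is Lemma 6, and for $s>8$ it follows by induction on $s$. Lemma 6 also bounds $|U(0)|_s$. Set
$$X(t)=1+\sum_{|\alpha|\le s}[\partial^\alpha U]_t .$$

Call a component of $\partial^\gamma U$ a *factor of weight* $|\gamma|$, and call $\partial^\gamma w$ a factor of weight $|\gamma|+1$. By (1.3), a factor of weight $j$ is bounded in $H^l$ by $C|U|_{j+l}$. Consequently:

- factors of weight at most $s-4$ are bounded in $L^\infty$;
- factors of weight $s-3$ are bounded in $L^4$.

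In particular $(v,b)$ is bounded in $C^3$, so Proposition 5 applies with $n=b_z$. Moreover (2.2) and (2.3) give
$$|U(t)|_{s-1}\le CX(t). \tag{4.2}$$

Call a product of factors *tame* if each weight is at most $s$ and the sum of the weights is at most $s+2$. A linear combination of tame products, with constant coefficients bounded independently of $\varepsilon$, is also called tame.

**Step 1: every tame $P$ satisfies $[P]_t\le CX(t)$.** Let $j$ be the largest weight in a tame product.

- Suppose $j\le s-3$. At most two factors have weight $s-3$, since $3(s-3)>s+2$. The product is therefore bounded in $L^2$.
- Suppose $j=s-2$ or $j=s-1$. The other factors have weight at most $4$ and are bounded in $L^\infty$. Use (4.2).
- Suppose $j=s$. The product $a$ of the other factors has total weight at most $2$, so $a$ and $Da$ are bounded. By (2.2), it suffices to estimate the factor of weight $s$.

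In the last case, a derivative of $U$ is controlled by the definition of $X$. It remains to estimate $\partial^\gamma w$ with $|\gamma|=s-1$. Apply $\partial^\gamma$ to
$$\partial_tb+u\cdot\nabla_hb+w\,b_z=0 .$$
This expresses $b_z\,\partial^\gamma w$ as a sum of tame products of the types already treated. Since $b_z\ge\delta$, (2.2) gives $[\partial^\gamma w]_t\le CX(t)$.

**Step 2: lower-order and tangential derivatives.** We show that, for $|\alpha|\le s$,
$$[\partial^\alpha U]_t\le C+C\int_0^tX . \tag{4.3}$$
If $|\alpha|\le s-1$, then $D\partial^\alpha U$ is tame, and (2.3) gives (4.3).

Suppose that $|\alpha|=s$ and that $\partial^\alpha$ contains no $\partial_z$. Then $\partial^\alpha v$ is admissible. Each product in $\rho Du$, $\rho D(\varepsilon w)$ and $Db$ has factors of weight at most $1$ and total weight at most $2$. Leibniz' rule therefore gives, modulo tame terms,
$$\begin{aligned}\partial^\alpha(\rho Du)&\equiv\rho\,(D\partial^\alpha u+\partial^\alpha w\,u_z),\\ \partial^\alpha(\rho D(\varepsilon w))&\equiv\rho\,D\partial^\alpha(\varepsilon w)+\rho\,\partial^\alpha(\varepsilon w)\,w_z,\\ \partial^\alpha Db&\equiv D\partial^\alpha b+b_z\,\partial^\alpha w .\end{aligned}$$
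The last term on the second line is also tame. Thus $\partial^\alpha(v,b,p)$ solves (3.1) with tame $F$, and Proposition 5 gives (4.3).

**Step 3: vertical derivatives.** Let $\omega=u_z-\varepsilon\nabla_h(\varepsilon w)$. Eliminating the pressure, we obtain, for $i=1,2$,
$$\begin{aligned}\rho D\omega_i&=-\partial_ib-\rho_zDu_i-\rho\,v_z\cdot\nabla u_i+\varepsilon\,\partial_i\rho\,D(\varepsilon w)+\rho\,(\varepsilon\partial_iv)\cdot\nabla(\varepsilon w),\\ Db_z&=-v_z\cdot\nabla b .\end{aligned}$$
Here $v_z=(u_z,-\nabla_h\cdot u)$ and $\varepsilon\partial_iv=(\varepsilon\partial_iu,\partial_i(\varepsilon w))$. The right sides therefore contain only factors of weight at most $1$, with total weight at most $3$.

Apply $\partial^\gamma$ with $|\gamma|=s-1$. The right sides and the commutators on the left are tame. Step 1, (2.2) and (2.3) give
$$[\partial^\gamma\omega]_t+[\partial^\gamma b_z]_t\le C+C\int_0^tX .$$
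Finally,
$$\partial_z\partial^\gamma u=\partial^\gamma\omega+\varepsilon\nabla_h\partial^\gamma(\varepsilon w),\qquad \partial_z\partial^\gamma(\varepsilon w)=-\varepsilon\nabla_h\cdot\partial^\gamma u. \tag{4.4}$$
Induction on the number of $z$-derivatives proves (4.3) in all cases.

Gronwall's lemma now gives $X(T)\le C$. By (4.2), $|U|_{s-1}\le C$. Since $s-1\ge7$, this bounds $(v,b)$ in $C^4$.

**Step 4: fractional regularity.** Let $q$ be a spatial derivative of $U$ of order at most $s-1$, viewed in the variables $(t,y)$. Since $\nabla_yq=A^\top\nabla q$, (2.2) shows that $Jq$ is bounded in $L^\infty_tH^1_y$ and that $JDq$ is bounded in $L^\infty_tL^2_y$.

For a Hilbert space $H$, the operator $J$ maps $L^\infty(0,T;H)$ boundedly into $C^{1/2}([0,T];H)$. Hence $q=q(0)+J(JDq)$ is bounded in $C^{1/2}_tL^2_y$, and $Iq=J(Jq)$ is bounded in $C^{1/2}_tH^1_y$.

For $0<\tau\le T$, let $q_\tau$ be the average of $q$ over a subinterval of $[0,T]$ of length $\tau$ containing $t$. Then
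$$\|q(t)-q_\tau\|+\tau\|q_\tau\|_{H^1_y}\le C\tau^{1/2}.$$
So $q(t)$ is bounded in the interpolation space $(L^2,H^1)_{1/2,\infty}$, which embeds in $H^\theta$ for $0\le\theta<\frac12$. Composition with $\Phi_t^{-1}$ is bounded on these spaces. This proves the last assertion. ∎

## 5. Stability

**Proposition 8.** *Let $(v,b)$ solve (1.2). Let $\tilde v$ be admissible and, with $\tilde\rho=1-\kappa\tilde b$ and $\tilde D=\partial_t+\tilde v\cdot\nabla$, suppose that*
$$\tilde\rho\tilde D\tilde u+\nabla_h\tilde p=R_u,\qquad \varepsilon^2\tilde\rho\tilde D\tilde w+\partial_z\tilde p-\tilde b=R_w,\qquad \tilde D\tilde b=R_b,$$
*where the residuals are $C^2$. Assume that $(v,b)$ and $(\tilde v,\tilde b)$ have $C^3$ norms at most $\Lambda$, and that $\rho,\tilde\rho,\mu,\tilde\mu\ge\delta$. Then, with $\tilde U=(\tilde u,\varepsilon\tilde w,\tilde b)$,*
$$\sup_{t\le T}\|U-\tilde U\|\le C(\Lambda,\delta,\bar T)\,d,$$
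*where*
$$d=\|(U-\tilde U)(0)\|_{H^1}+\|(R_u,R_b)\|_{C^1}+\|R_w\|_{C^2}.$$

*Proof.* Bars denote arithmetic means of the two states, and $\bar D=\partial_t+\bar v\cdot\nabla$. Let $\rho^\flat=2\rho\tilde\rho/(\rho+\tilde\rho)$. The function $(\xi,\tau)\mapsto|\xi|^2/\tau$ is convex for $\tau>0$, so
$$\bar b_z-\tfrac14\rho^\flat|\bar u_z|^2\ge\tfrac12(\mu+\tilde\mu)\ge\delta .$$
Set $\dot v=v-\tilde v$, $\dot p=p-\tilde p$ and $\dot b=b-\tilde b-R_w$. We use the identities
$$Dq-\tilde D\tilde q=\bar D(q-\tilde q)+\dot v\cdot\nabla\bar q,\qquad \rho a-\tilde\rho\tilde a=\rho^\flat(a-\tilde a)+(\rho-\tilde\rho)\frac{\rho a+\tilde\rho\tilde a}{\rho+\tilde\rho}.$$
They show that $(\dot v,\dot b,\dot p)$ solves (3.1) with coefficients $(\bar v,\rho^\flat,\bar b_z)$ and sources
$$\begin{aligned}f&=-\rho^\flat\,\dot u\cdot\nabla_h\bar u+\kappa(\dot b+R_w)\,c_h-R_u,\\ g&=-\rho^\flat\,\varepsilon\dot v\cdot\nabla\bar w+\varepsilon\kappa(\dot b+R_w)\,c_3,\\ h&=-\dot u\cdot\nabla_h\bar b-R_b-\bar DR_w .\end{aligned}$$
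Here $c=(\rho Dv+\tilde\rho\tilde D\tilde v)/(\rho+\tilde\rho)$. Thus $F=B\dot U+G$ with $\|B\|_{C^2}\le C$ and $\|G\|_{C^1}\le Cd$.

At $t=0$, the third equation of (3.1) and (1.3) give $\|\partial_t\dot b\|\le Cd$. Replacing $\dot p$ by $\dot p-\int_0^z\dot b$ and testing the first two equations against $\partial_t\dot v$ gives the same bound for $\partial_t(\dot u,\varepsilon\dot w)$. Hence $|\dot U(0)|_1\le Cd$.

Define $J$ using the flow of $\bar v$, and put
$$X(t)=d+\sum_{|\alpha|\le1}[\partial^\alpha\dot U]_t .$$
Let $\mathcal L$ be the class of linear combinations of $\dot U,\partial\dot U,G,\partial G$ whose coefficients are bounded in $C^1$. By (2.2), every $P\in\mathcal L$ satisfies $[P]_t\le CX(t)$. The class contains $\bar D\dot U$, and also
$$\dot w=(h-\bar D\dot b)/\bar b_z,\qquad \partial_z\dot w=-\nabla_h\cdot\dot u .$$

Applying $\partial_t$, $\partial_1$ or $\partial_2$ to (3.1) therefore gives the same system for the derivative, with source in $\mathcal L$. Next, let $\dot\omega=\dot u_z-\varepsilon^2\nabla_h\dot w$. The identity
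$$\partial_z\big(\rho^\flat(\bar D\dot u+\dot w\,\bar u_z)-f\big)-\varepsilon\nabla_h\big(\rho^\flat\bar D(\varepsilon\dot w)-g\big)=-\nabla_h\dot b$$
shows that $\bar D\dot\omega\in\mathcal L$. Differentiating the third equation in $z$ shows that $\bar D\dot b_z\in\mathcal L$.

Proposition 5, (2.3) and (4.4) with $\gamma=0$ now give $X(t)\le Cd+C\int_0^tX$. So $X\le Cd$, and (2.3) yields $\|\dot U(t)\|\le Cd$. ∎

A solution of (1.2) with another parameter $\tilde\varepsilon$ fits this proposition, with
$$R_u=0,\qquad R_b=0,\qquad R_w=(\varepsilon^2-\tilde\varepsilon^2)\,\tilde\rho\,\tilde D\tilde w. \tag{5.1}$$

## 6. Proofs of Theorems 1 and 2

The lower bound on $\rho$ is preserved in time because $D\rho=0$.

**Lemma 9.** *Given $M_0,M,\delta,\bar T$, there is $\tau>0$ with the following property. Let $0<\varepsilon\le1$ and $0\le T\le\bar T$. Suppose that a smooth solution on $[0,T]$ satisfies*
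$$\|U(0)\|_{H^8}\le M_0,\qquad \|U\|_{H^6}\le M,\qquad \rho,\mu\ge\delta .$$
*Then it extends smoothly to $[0,T+\tau]$, with $\|U\|_{H^6}\le M+1$ and $\mu\ge\delta/2$.*

*Proof.* As long as the two weaker bounds hold and $t\le\bar T+1$, Proposition 7 bounds every Sobolev norm. By (LE), the solution continues. The case $s=8$ bounds $\|\partial_tU\|_{H^6}+\|\partial_t\mu\|_{L^\infty}$ by a constant depending only on $M_0,M,\delta,\bar T$. The weaker bounds therefore persist for a fixed time beyond $T$. ∎

### Proof of Theorem 1

*Approximation.* Choose $\varepsilon_j\in(0,1]$ with $\varepsilon_j\to\varepsilon$, and smooth admissible data such that
$$U_0^j=(u_0^j,\varepsilon_jw_0^j,b_0^j)\to U_0\quad\text{in }H^s .$$
To do so, truncate the horizontal Fourier series of $u_0$ and $b_0$. Approximate the finitely many remaining coefficients in $H^s(0,1)$ by smooth functions with the same means, and define $w_0^j$ by (1.3). Take $\varepsilon_j=\varepsilon$ if $\varepsilon>0$, and let $\varepsilon_j\to0$ sufficiently fast otherwise.

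Let $U^j$ be the smooth solutions given by (LE). Call $T$ *good* if, for all large $j$, the solution $U^j$ exists on $[0,T]$, with $\|U^j\|_{H^6}$ bounded above and $\mu^j$ bounded below by positive constants independent of $j$. Let $T^*$ be the supremum of the good times.

Lemma 9 with $T=0$ provides a good time $2T_0$, depending only on $M_0$ and $\delta$. On $[0,2T_0]$ we have $\mu^j\ge\delta/4$ and $\|U^j\|_{H^6}\le M_0+2$ for large $j$.

*Convergence.* Fix $0<T<T^*$. Proposition 7 bounds $(v^j,b^j)$ in $C^4$, and $U^j$ in $L^\infty(0,T;H^{s'})$ for every $s'<s-\frac12$. By Proposition 8 and (5.1), the sequence $(u^j,b^j)$ is Cauchy in $C([0,T];L^2)$.

Interpolation and (1.3) show that $U^j$ converges in $C([0,T];H^{s'})$ for every such $s'$. By the Arzelà–Ascoli theorem, $(v^j,b^j)$ converges in $C^3$. Since gradients form a closed subspace of $L^2$, the limit solves (1.2).

If the limit satisfies $\|U\|_{H^6}\le M$ and $\mu\ge\delta'$ on $[0,T]$, then for large $j$
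$$\|U^j\|_{H^6}\le M+1,\qquad \mu^j\ge\delta'/2\qquad\text{on }[0,T]. \tag{6.1}$$
Thus the $H^{s-1}$, $C^3$ and $H^{s'}$ estimates of Proposition 7 also hold for the limit. This proves (b). Part (c) follows from Proposition 8.

*Continuation.* Suppose that $T^*<\infty$, and that $\|U\|_{H^6}\le M$ and $\mu\ge\delta'>0$ on $[0,T^*)$. By (6.1) and Lemma 9, the time $T+\tau$ is good for every $T<T^*$, with $\tau$ independent of $T$. This contradicts the definition of $T^*$.

*Uniqueness.* Suppose that another $C^3$ solution agrees with ours at some time. By continuity, both satisfy $\mu>0$ slightly beyond that time, and there they agree by Proposition 8. A connectedness argument completes the proof of (a). ∎

### Proof of Theorem 2

Put
$$M=1+\sup_{t\le T}\|U^0\|_{H^6},\qquad \delta'=\tfrac12\min_{[0,T]\times\bar\Omega}\mu^0 .$$
For small $\varepsilon$, let $T_\varepsilon$ be the supremum of the times $t<\min(T,T_\varepsilon^*)$ such that $\|U^\varepsilon\|_{H^6}\le M$ and $\mu^\varepsilon\ge\delta'$ on $[0,t]$. The continuation criterion gives $T_\varepsilon<T_\varepsilon^*$.

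On $[0,T_\varepsilon]$, the solution $U^\varepsilon$ is bounded in $H^7$ and $(v^\varepsilon,b^\varepsilon)$ is bounded in $C^3$, uniformly in $\varepsilon$. Proposition 8 and (5.1) give
$$\|(u^\varepsilon-u^0,\;b^\varepsilon-b^0)\|\le C\varepsilon^2 .$$
Hence $\|U^\varepsilon-U^0\|\le C\varepsilon$, and by interpolation $\|U^\varepsilon-U^0\|_{H^6}\le C\varepsilon^{1/7}$.

For small $\varepsilon$, both inequalities defining $T_\varepsilon$ are therefore strict on $[0,T_\varepsilon]$. It follows that $T_\varepsilon=T$. Convergence in $H^{s'}$ follows by interpolation with the uniform bounds. ∎

## 7. Proof of Theorem 3

### 7.1 The constant $1/4$

Linearize (1.2) at a shear flow $(V,B)$, and put $n=B'$. For each integer $k\ge1$, the functions
$$(\dot u_1,\dot w,\dot b,\dot p)=e^{ik(x_1-ct)}\Big(-\big((V-c)F\big)',\ ik(V-c)F,\ -nF,\ (V-c)^2F'\Big),$$
with $\dot u_2=0$, solve the linearized equations provided that
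$$\big((V-c)^2F'\big)'+nF=0,\qquad F=0\ \text{on the walls}. \tag{7.1}$$
We construct a nonzero solution with $\operatorname{Im}c>0$. An affine change of $z$, with the matching rescaling of $n$, preserves (7.1) and the ratio $n/V'^2$. We may therefore work on $(-3,3)$.

**A piecewise linear profile.** We start from the classical broken-line shear layer. Write $\ell=\frac14-\nu^2$ with $0<\nu<\frac12$, and take
$$V_*(z)=\max(-1,\min(z,1)),\qquad n_*=\ell\,V_*'^2,\qquad c=i\gamma,\quad\gamma>0 .$$
On $[-1,1]$, a solution of the differential equation is
$$F=\xi^{-1/2+\nu}+\xi^{-1/2-\nu},\qquad \xi=\frac{\gamma+iz}{\sqrt{1+\gamma^2}} .$$
It satisfies $F(-z)=\overline{F(z)}$. With $\vartheta=\arctan(1/\gamma)$,
$$(1-i\gamma)\frac{F'(1)}{F(1)}=-\frac12+i\nu\tan(\nu\vartheta).$$
On the two outer intervals, extend $F$ affinely so that $F(\pm3)=0$. The derivatives match at $z=\pm1$ exactly when $F'(1)/F(1)=-\frac12$, that is, when
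$$\gamma=2\nu\tan\big(\nu\arctan(1/\gamma)\big).$$
The right side has a positive limit as $\gamma\to0$ and tends to $0$ as $\gamma\to\infty$. So this equation has a positive root.

**Smoothing.** Let $\Delta(c)=F(3)$, where
$$F'=\frac{P}{(V-c)^2},\qquad P'=-nF,\qquad (F,P)(-3)=(0,1).$$
The function $\Delta$ is holomorphic for $\operatorname{Im}c>0$. It is not identically zero, since $c^2\Delta(c)\to6$ as $|c|\to\infty$. It depends continuously on $(V,n)\in L^\infty\times L^1$, locally uniformly in $c$. For $(V_*,n_*)$ it vanishes at $i\gamma$.

Choose real polynomials $V_j\to V_*$ in $H^1$, and set $n_j=\ell V_j'^2+1/j$. By Hurwitz's theorem, for large $j$ problem (7.1) has a nonzero solution with $\operatorname{Im}c>0$. Fix such a profile as $\underline U$.

**The nonlinear statement.** Suppose that $s,T,C$ as in (a) exist. Fix $k$, and perturb $\underline U$ by $\eta$ times the real part of the mode above. The assumed bounds and interpolation give $\|U-\underline U\|_{H^2}=O_k(\eta^{2/3})$. The terms quadratic in the perturbation are therefore $O_k(\eta^{4/3})$ in $L^2$.

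Let $\Pi$ subtract the vertical mean. Up to these errors, the Fourier coefficients at wave vector $(k,0)$ satisfy
$$\partial_t\hat u_1=-\Pi\Big(ikV\hat u_1+V'\hat w+ik\int_0^z\hat b\Big),\qquad \partial_t\hat b=-ikV\hat b-n\hat w,$$
where $\hat w=-ik\int_0^z\hat u_1$. This is a linear differential equation with bounded generator on $L^2(0,1)^2$.

Use Duhamel's formula, divide by $\eta$, and let $\eta\to0$. We obtain $e^{kT\operatorname{Im}c}\le C'k^s$, with $C'$ independent of $k$. This is false for large $k$. ∎

### 7.2 The loss of half a derivative

We use the hydrostatic form of the classical sheared plane waves (compare [Ha]). Let
$$\lambda=\tfrac12+i\sqrt{n-\tfrac14},\qquad m=\xi+k(T-t),\qquad \xi>0 .$$
Since $\lambda(\lambda-1)+n=0$, direct substitution shows that
$$(\Psi,\dot b,\dot p)=\big(m^{\lambda-2},\ i\lambda m^{\lambda-1},\ \lambda m^{\lambda-2}\big)\,e^{i(kx_1+mz)},\qquad \dot v=(\partial_z\Psi,0,-\partial_1\Psi),$$
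solves the equations linearized at the Couette flow, for $0\le t\le T$ and $z\in\mathbb R$. The amplitudes of $\dot u$ and $\dot b$ are proportional to $m^{-1/2}$.

Fix $0<\theta<\min(1,\,s'-s+\frac12)$ and a nonzero $\chi\in C_c^\infty(1,2)$. Put $L=k^\theta$, and integrate these solutions against $\chi(\xi/L)e^{-i\xi/2}\,d\xi$.

Since $m\ge L$, repeated integration by parts in $\xi$ shows that the resulting functions and all their derivatives are $O(k^{-\infty})$ for $\frac14\le|z-\frac12|\le\frac12$. Multiply $\Psi$, $\dot b$ and $\dot p$ by a fixed cutoff in $C_c^\infty(0,1)$ equal to $1$ on $[\frac14,\frac34]$. Take real parts, and recompute $\dot v$ from $\Psi$.

We obtain an admissible solution of the linearized equations, up to residuals that are $O(k^{-\infty})$ in $C^2$. Direct estimation of the integrals gives
$$\|(\dot v,\dot b)\|_{C^j}\le C_jk^{1+j}.$$
At $t=0$ we have $m\asymp k$, and at $t=T$ we have $m\asymp L$. By Plancherel's theorem,
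$$\|\dot U(0)\|_{H^s}\le Ck^{s-1/2}L^{1/2},\qquad \|\dot U(T)\|\ge c_0>0 .$$

Set $\eta=k^{1/2-s}L^{-1}$ and $\tilde U=\underline U+\eta\dot U$. Then $\tilde U(0)\to\underline U$ in $H^s$. Since $s\ge8$, we have $\eta k^4\to0$. So $(\tilde v,\tilde b)$ converges to the Couette flow in $C^3$, and its residuals satisfy
$$\|(R_u,R_b)\|_{C^1}+\|R_w\|_{C^2}\le C\eta^2k^4+O(k^{-\infty})=o(\eta).$$

Let $U^k$ be the exact solution with data $\tilde U(0)$. For small $T$, independent of $k$, Theorem 1(b) and Proposition 8 give $\|U^k(T)-\tilde U(T)\|=o(\eta)$. The part of $U^k(T)$ at horizontal frequencies $\pm(k,0)$ thus has $L^2$ norm at least $c_0\eta/2$ for large $k$. Therefore
$$\|U^k(T)\|_{H^{s'}}\ge c\,\eta\,k^{s'}=c\,k^{s'-s+1/2-\theta}\to\infty .\qquad ∎$$
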